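# A dichotomy for Turán numbers in the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\operatorname{ex}(Q_n,H)$ be the largest number of edges in an $H$-free subgraph of the hypercube $Q_n$. Zhu proved that $\operatorname{ex}(Q_n,H)=O(n^{1-\varepsilon}2^n)$, for some $\varepsilon=\varepsilon(H)>0$, when $H$ belongs to a class built from series-parallel networks. We prove the converse: every other graph satisfies $\operatorname{ex}(Q_n,H)=n^{1-o(1)}2^n$. This characterises the graphs whose hypercube Turán number has a power saving. It also characterises the graphs whose hypercube Ramsey number is polynomial in the number of colours.

## 1. Introduction

A central open problem about the hypercube is to decide which graphs $H$ have zero Turán density, meaning $\operatorname{ex}(Q_n,H)=o(e(Q_n))$, where $e(Q_n)=n2^{n-1}$. We say that $H$ has a *power saving* if $\operatorname{ex}(Q_n,H)=O(n^{-\varepsilon}e(Q_n))$ for some $\varepsilon>0$.

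### Previous results

**Upper bounds.** Chung [6] and Füredi and Özkahya [10] proved that $C_8$ and all even cycles of length at least 12 have zero density. Conlon [7] extended this to all graphs with a partite representation, and Axenovich [2] to graphs whose blocks have one. The most general result is due to Zhu [13]. He obtained a power saving for a class of graphs defined from series-parallel networks, which contains all the earlier examples. He raised the possibility that his construction is a complete classification, and verified this in some small cases.

**Lower bounds.** Three obstructions to zero density are known.

1. $H$ may fail to be *layered*, that is, to embed between two consecutive levels of a cube. See Axenovich, Martin and Winter [3], and Behague, Leader, Morrison and Williams [5] for examples of arbitrarily large girth.
2. $H$ may fail to be *Ramsey*: a bounded number of colours may suffice to colour the edges of every $Q_n$ with no monochromatic $H$. Alon, Radoičić, Sudakov and Vondrák [1] characterised the Ramsey graphs.
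3. $H$ may be excluded by linear algebra over a finite field. This method of Ellis, Ivan and Leader [9] was used by Grebennikov and Marciano [11] for $C_{10}$, and by Axenovich and Pejić [4] for layered graphs of large girth.

To our knowledge, no general converse to any of the upper bounds was known.

### Zhu's class

A *formula* on a finite nonempty set $E$ is an expression built from binary gates $\vee$ and $\wedge$ in which each variable $y_i$, $i\in E$, occurs exactly once. A point $y\in\{0,1\}^E$ is *tight* for a formula $f$ if, when $f$ is evaluated at $y$,

- no $\vee$-gate has both inputs equal to 1, and
- no $\wedge$-gate has both inputs equal to 0.

Let $V(f)$ be the set of tight points, and let $H(f)$ be the subgraph of the cube induced by $V(f)$. For example, $H((y_1\vee y_2)\wedge(y_3\vee y_4))$ is an 8-cycle.

**Definition.** A graph is *SP-cubical* if it is isomorphic to a subgraph of $H(f)$ for some formula $f$.

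Read $\vee$ as parallel composition and $\wedge$ as series composition of two-terminal networks. The tight points are then the spanning trees of the network, together with its two-component spanning forests that separate the terminals. So the SP-cubical graphs are exactly those covered by Zhu's theorem.

### New results

All forbidden graphs are finite and have at least one edge.

**Theorem 1.** *Let $H$ be a graph on $v$ vertices that is not SP-cubical (so $v\ge3$). There is a constant $C=C(v)$ such that, for all $n\ge 2$,*
$$\operatorname{ex}(Q_n,H)\ \ge\ \exp\!\big(-C(\log n)^{1-1/(v-2)}\big)\,e(Q_n).$$
*The $H$-free subgraph may be taken to be an induced subgraph of $Q_n$.*

Let $R(H;r)$ be the least $n$ such that every $r$-colouring of $E(Q_n)$ contains a monochromatic $H$. Put $R(H;r)=\infty$ if there is no such $n$.

**Corollary 2.** *For every graph $H$, the following are equivalent.*

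1. *$H$ is SP-cubical.*
2. *$H$ has a power saving.*
3. *There is $K$ such that $R(H;r)\le r^K$ for all $r\ge2$.*

*If these conditions fail, then $\operatorname{ex}(Q_n,H)=n^{1-o(1)}2^n$.*

The implication $1\Rightarrow2$ is Zhu's, and $2\Rightarrow 3$ is immediate. The converses are new. They come from one explicit colouring, which avoids all non-SP-cubical graphs of a given size at once.

**Theorem 3.** *For $m,n\ge2$ there is a colouring of $E(Q_n)$ with at most $2^b$ colours, where*
$$b\le m^2\,2^{m-2}(\log_2 n)^{1-1/(m-1)},$$
*in which every connected monochromatic subgraph using at most $m$ edge directions is SP-cubical.*

Sections 2–4 prove these results. Section 5 gives a graph to which Theorem 1 applies although it is layered, is Ramsey, and satisfies the linear-algebraic condition of [11]. Section 6 proves a converse to Zhu's companion theorem on vertex sets, for spanning-tree patterns.

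We do not prove that every non-SP-cubical graph has positive density. Theorem 1 shows that if some further graph has zero density, then its extremal density decays more slowly than every power of $n$.

## 2. Read-once subgraphs of the lattice

Our induction replaces groups of coordinates by their sums. We therefore work in the integer lattice rather than the cube.

For a finite set $I$, regard $\mathbb Z^I$ as the graph with edges $\{x,x+e_i\}$. We denote this edge by $(x,i)$ and call $i$ its *direction*. The *level* of $x$ is $|x|=\sum_i x_i$.

A *pattern* is a finite connected subgraph $F$ of $\mathbb Z^I$ with at least one edge. Let $E$ be its set of directions. Coordinates outside $E$ are constant on $F$. For $x\in V(F)$, define $\bar x\in\mathbb Z^E$ by
$$\bar x_i=x_i-\min_{z\in V(F)}z_i .$$
Call $F$ *read-once* if there is a formula $f$ on $E$ such that $\bar x\in V(f)$ for all $x\in V(F)$. In that case $x\mapsto\bar x$ embeds $F$ in $H(f)$, so $F$ is SP-cubical.

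At a tight point, a gate with inputs $a,b$ outputs $a+b$ if it is an $\vee$-gate, and $a+b-1$ if it is an $\wedge$-gate. Hence
$$f(y)=|y|-\#\{\wedge\text{-gates of }f\}\qquad\text{for }y\in V(f). \tag{1}$$

Suppose $F$ is read-once with formula $f$. By (1), $f(\bar x)-|x|$ is constant on $F$. Since $|x|$ is not constant on $F$ and $f$ takes values in $\{0,1\}$, it follows that
$$f(\bar x)=|x|-\min_{z\in V(F)}|z|\qquad\text{for }x\in V(F). \tag{2}$$

**Lemma 4.** *If a pattern $F$ lies in two consecutive levels and uses each of its directions exactly once, then it is read-once.*

*Proof.* A cycle uses each of its directions at least twice, so $F$ is a tree. Each coordinate in $E$ changes along just one edge, so we may assume that $F\subseteq\{0,1\}^E$. We use induction on $|E|$. If $|E|=1$, take $f$ to be the single variable.

Otherwise let $p$ be a leaf, joined to $q$ in direction $i$. Let $w$ be another neighbour of $q$, joined in direction $j$. Then $p$ and $w$ have the same level. By induction, $F-p$ is read-once with some formula $g$ on $E\setminus\{i\}$.

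Suppose $p=q+e_i$ and $w=q+e_j$. Obtain $f$ from $g$ by replacing $y_j$ with $y_j\vee y_i$. Coordinate $i$ is 0 on $F-p$, so all these vertices are tight for $f$. At $p$, the new gate has inputs $0,1$ and outputs $1=w_j$. Since $p$ agrees with $w$ outside $\{i,j\}$, it is also tight.

If instead $p=q-e_i$ and $w=q-e_j$, replace $y_j$ with $y_j\wedge y_i$. The same argument applies with 0 and 1 interchanged. ∎

## 3. The colouring

A *symmetric colouring of width $b$* on $I$ is given by a map $\kappa:I\times I\to\mathbb F_2^b$ with $\kappa(i,j)=\kappa(j,i)$. It gives the edge $(x,i)$ of $\mathbb Z^I$ the colour
$$c_\kappa(x,i)=\sum_{j\in I}x_j\,\kappa(i,j).$$
Call it *$m$-good* if every monochromatic pattern with at most $m$ directions is read-once.

The *basic colouring* has width 2 and is given by $\kappa(i,j)=(\mathbf 1_{i=j},1)$. It colours $(x,i)$ by the parities of $x_i$ and $|x|$.

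**Lemma 5.** *Let $F$ be a pattern that is monochromatic in the basic colouring. Then $|x|$ takes exactly two consecutive values on $F$, and so does $x_i$ for each direction $i$ of $F$. Moreover, the basic colouring is 2-good.*

*Proof.* Let $\lambda(x)$ be $|x|$ or $x_i$. Each edge of $F$ that changes $\lambda$ joins values $a$ and $a+1$, where the parity of $a$ is fixed by the colour. Distinct pairs $\{a,a+1\}$ of this kind are disjoint. Since $F$ is connected, only one pair occurs.

If $F$ has at most two directions, it therefore lies in two consecutive levels of a unit square. So it uses each of its directions once, and Lemma 4 applies. ∎

The next lemma is the main step. We name the directions by words, so that the directions of a pattern form a tree of prefixes. If every node of this tree has fewer than $m$ children, induction handles each node and we compose the resulting formulas. Otherwise all the directions separate at one node, and a short checksum forces each direction to be used only once. A single checksum serves all depths of the tree, which keeps the width small.

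Colouring a pair of words by their first differing letters is an idea from the work of Mubayi [12] and of Conlon, Fox, Lee and Sudakov [8] on the Erdős–Gyárfás problem.

**Lemma 6.** *Let $m\ge3$ and $\ell,D\ge1$. Suppose a set $A$ of size $2^\ell$ has an $(m-1)$-good symmetric colouring $\kappa'$ of width $b$. Then $I=A^D$ has an $m$-good symmetric colouring of width $2+Db+m\ell$.*

*Proof.* Identify $A$ with the field of order $2^\ell$, and put
$$h(a)=(1,a,\dots,a^{m-1})\in A^m\cong\mathbb F_2^{m\ell}.$$
By the Vandermonde determinant, the values of $h$ at any $m$ distinct points are linearly independent over $A$, and hence over $\mathbb F_2$.

Write elements of $I$ as words $i=i_1\dots i_D$. Let $\kappa(i,j)$ be the concatenation of the following parts.

- **(a)** The basic colouring $(\mathbf 1_{i=j},1)$.
- **(b)** For each $t=1,\dots,D$, the vector $\kappa'(i_t,j_t)$ if $i$ and $j$ have the same first $t-1$ letters, and $0$ otherwise.
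- **(c)** The vector $h(i_\tau)+h(j_\tau)$, where $\tau$ is the first position at which $i$ and $j$ differ. This part is $0$ if $i=j$.

This map is symmetric and has the stated width.

Let $F$ be a monochromatic pattern with direction set $E$, where $|E|\le m$. Let $T$ be the set of prefixes of words in $E$, including the empty word and the words of $E$ themselves. For $u\in T$ of length less than $D$, put
$$C(u)=\{a\in A:ua\in T\}.$$
Thus $1\le |C(u)|\le m$.

**Case 1: $|C(u)|=m$ for some $u$.**

Let $u$ have length $t-1$. Then $E$ consists of $m$ words, all beginning with $u$, whose $t$-th letters are distinct.

Take two edges $(x,i)$ and $(x',i)$ of $F$ with the same direction, and put $\Delta=\{j:x_j\ne x'_j\}\subseteq E$. By part (a) and Lemma 5, every coordinate in $E$ takes just two consecutive values on $F$. So $x_j-x'_j=\pm1$ for $j\in\Delta$. Also $i\notin\Delta$, because $x_i$ and $x_i'$ both equal the smaller value of coordinate $i$.

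Comparing part (c) of the two colours gives
$$\sum_{j\in\Delta}\big(h(i_t)+h(j_t)\big)=0.$$
The vectors $h(j_t)$, $j\in E$, are linearly independent, and $h(j_t)$ has coefficient 1 in this sum for each $j\in\Delta$. Hence $\Delta=\varnothing$.

So $F$ uses each of its directions exactly once. It lies in two consecutive levels by Lemma 5, and is therefore read-once by Lemma 4.

**Case 2: $|C(u)|\le m-1$ for all $u$.**

For a word $u$, let $x(u)$ be the sum of $x_j$ over all $j\in I$ that begin with $u$. For $x\in V(F)$, put
$$y_u(x)=x(u)-\min_{z\in V(F)}z(u).$$

Fix $u\in T$ of length $t-1<D$. Define $\pi_u:\mathbb Z^I\to\mathbb Z^A$ by $(\pi_ux)_a=x(ua)$. If $i$ does not begin with $u$, then $\pi_u$ collapses the edge $(x,i)$ to a point. If $i$ begins with $u$, then $\pi_u$ maps $(x,i)$ to the edge $(\pi_ux,i_t)$. In the latter case, the $t$-th component of part (b) of the colour of $(x,i)$ is
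$$\sum_{a\in A}x(ua)\,\kappa'(i_t,a)=c_{\kappa'}(\pi_ux,i_t).$$

Therefore $\pi_u(F)$ is a pattern in $\mathbb Z^A$, has direction set $C(u)$, and is monochromatic under $\kappa'$. Since $\kappa'$ is $(m-1)$-good, this pattern is read-once with some formula $g_u$ on $C(u)$. Apply (2) and note that $|\pi_ux|=x(u)$. For every $x\in V(F)$ we obtain
$$\big(y_{ua}(x)\big)_{a\in C(u)}\in V(g_u)
\quad\text{and}\quad
g_u\Big(\big(y_{ua}(x)\big)_{a\in C(u)}\Big)=y_u(x). \tag{3}$$

Now define formulas $f_u$ for $u\in T$, starting with the longest words. If $u\in E$, let $f_u$ be the variable indexed by $u$. Otherwise obtain $f_u$ from $g_u$ by substituting $f_{ua}$ for the variable indexed by $a$, for each $a\in C(u)$. The substituted formulas have disjoint sets of variables. So $f_u$ is a formula on the words of $E$ that begin with $u$.

For $u\in E$ we have $\bar x_u=y_u(x)$, which lies in $\{0,1\}$ by (3). Downward induction on the length of $u$, using (3), shows that the restriction of $\bar x$ to the variables of $f_u$ is tight for $f_u$ and gives it the value $y_u(x)$. Taking $u$ to be the empty word shows that $F$ is read-once. ∎

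**Proof of Theorem 3.** Fix $D\ge1$. We claim that, for each $m\ge2$, a set of size $2^{D^{m-1}}$ has an $m$-good symmetric colouring of width at most $m^2D^{m-2}$.

For $m=2$, this follows from Lemma 5. For $m\ge3$, apply Lemma 6 with $\ell=D^{m-2}$. The resulting width is at most
$$2+(m-1)^2D^{m-2}+mD^{m-2}\le(m^2-m+3)D^{m-2}\le m^2D^{m-2}.$$

Now take
$$D=\big\lceil(\log_2n)^{1/(m-1)}\big\rceil\le2(\log_2n)^{1/(m-1)}.$$
Then $2^{D^{m-1}}\ge n$. Restrict the colouring to $n$ of the coordinates, setting the others to zero, and then to $\{0,1\}^n$. ∎

## 4. The dichotomy

We first note that a disjoint union of SP-cubical graphs is SP-cubical. By induction, every formula has tight points of both values. So, for formulas $f,g$ on disjoint sets, $H(f\vee g)$ contains copies of both $H(f)$ and $H(g)$. If $z,z'$ are new variables, then $H((f\vee g)\wedge(z\vee z'))$ contains two disjoint copies of $H(f\vee g)$, at $(z,z')=(1,0)$ and $(0,1)$.

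**Proof of Theorem 1.** Some component $H_0$ of $H$ is not SP-cubical. Any copy of $H_0$ in a cube uses at most $v-1$ directions, since every coordinate that varies on the copy must vary along a spanning tree.

Use the colouring $c_\kappa$ of Theorem 3 with $m=v-1$. Every colour class is $H$-free, and some colour $\gamma\in\mathbb F_2^b$ appears on at least $2^{-b}e(Q_n)$ edges. This proves the bound.

To obtain an induced subgraph, define $\varphi:\{0,1\}^n\to\mathbb F_2^b$ by
$$\varphi(x)=\sum_{i<j}x_ix_j\,\kappa(i,j)+|x|\gamma .$$
For an edge $(x,i)$ of $Q_n$ we have $x_i=0$. By the symmetry of $\kappa$,
$$\varphi(x+e_i)-\varphi(x)=c_\kappa(x,i)+\gamma .$$
So an edge has colour $\gamma$ exactly when its ends lie in the same fibre of $\varphi$. There are at most $2^b$ fibres. One of them therefore induces an $H$-free graph with at least $2^{-2b}e(Q_n)$ edges. ∎

For completeness we prove the upper bound. The argument is Zhu's duplication argument, carried out in the whole cube.

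**Proposition 7** (Zhu [13]). *If $f$ has $k$ variables and $n\ge\max(16,2k)$, then*
$$\operatorname{ex}(Q_n,H(f))\le2n^{-2^{-k}}e(Q_n).$$

*Proof.* Let $G\subseteq Q_n$ have $\delta e(Q_n)$ edges, where $\delta\ge2n^{-2^{-k}}$.

A *placement* of a formula $g$ with $s$ variables assigns distinct coordinates of $Q_n$ to the variables, and values in $\{0,1\}$ to the other $n-s$ coordinates. It is *successful* if it maps every edge of $H(g)$ into $G$. Let $t(g)$ be the proportion of placements that are successful. For a single variable, $t(g)=\delta$.

Suppose $s<k$, and let $g'$ be obtained from $g$ by replacing $y_j$ with $y_j\vee y_{j'}$. Then $H(g')$ is the union of two copies of $H(g)$, lying in the faces $y_{j'}=0$ and $y_j=0$.

Group the placements of $g$ by forgetting which coordinate was assigned to $y_j$ and giving that coordinate the value 0. Allowing empty groups, there are $n(n-1)\cdots(n-s+2)\,2^{n-s+1}$ groups. The mean number of successful placements in a group is $d=t(g)(n-s+1)/2$.

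Successful placements of $g'$ correspond to ordered pairs of distinct successful placements of $g$ in the same group. By convexity,
$$t(g')\ge\frac{4d(d-1)}{(n-s+1)(n-s)}\ge t(g)^2-\frac{2t(g)}{n-s}.$$
Hence $t(g')\ge t(g)^2/2$ whenever $t(g)\ge8/n$. The same holds for $\wedge$, with 0 and 1 interchanged.

The formula $f$ is obtained from one variable by $k-1$ such replacements. By induction, the formula $g$ with $s\le k$ variables in this sequence satisfies
$$t(g)\ge2(\delta/2)^{2^{s-1}}\ge2n^{-1/2}\ge8/n.$$
In particular $t(f)>0$, so $G$ contains $H(f)$. ∎

**Proof of Corollary 2.** Proposition 7 gives $1\Rightarrow2$. Taking a largest colour class gives $2\Rightarrow3$.

If 1 fails, the proof of Theorem 1 gives a colouring of $Q_n$ with $n^{o(1)}$ colours and no monochromatic $H$. So 3 fails, and $\operatorname{ex}(Q_n,H)=n^{1-o(1)}2^n$. ∎

The criterion is decidable. A connected SP-cubical graph on $v\ge3$ vertices appears monochromatically in our $(v-1)$-good colouring when $n$ is large. It therefore embeds in $H(f)$ for a formula $f$ with at most $v-1$ variables.

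## 5. A graph that passes the earlier tests

Identify vertices of the cube with sets. Consider two conditions on a subgraph lying between levels $r-1$ and $r$.

- **(R)** The coordinates can be ordered so that, for each direction $i$, the *prefix sum* $\sum_{j<i}x_j$ is the same for all edges $(x,i)$.
- **(B)** There are vectors $v_0,v_1,v_2,\ldots\in\mathbb F_2^r$ such that $(v_i)_{i\in X}$ is a basis for each upper vertex $X$, and $(v_i)_{i\in Y\cup\{0\}}$ is a basis for each lower vertex $Y$.

A graph is Ramsey if and only if it has a layered embedding satisfying (R) [1]. The linear-algebraic construction of [11] excludes the embeddings that violate (B).

**Proposition 8.** *There is a graph that is not SP-cubical but has a layered embedding satisfying both (R) and (B).*

*Proof.* Let $F_0\subseteq Q_5$ be the tree on 11 vertices formed by the four paths
$$(35,\,345,\,34),\qquad(35,\,135,\,15),\qquad(35,\,235,\,23),\qquad(235,\,25,\,245,\,24,\,124).$$
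Its prefix sums in directions $1,\dots,5$ are $0,0,1,1,2$, so (R) holds.

Label five edges of the complete graph on $\{s,t,u,w\}$ by
$$1=sw,\qquad2=uw,\qquad3=wt,\qquad4=ut,\qquad5=su.$$
Each upper vertex of $F_0$ is a spanning tree. Each lower vertex becomes one when $st$ is added. Cycle matroids are representable over $\mathbb F_2$, so (B) holds.

Finally, inspection of the 11 vertices shows that
$$\text{every pair of coordinates takes both values }00\text{ and }11\text{ on }F_0. \tag{4}$$

**A substitution.** Let $F$ be a pattern in a cube, with $N$ vertices in two consecutive levels, and let $j$ be one of its directions. Choose $M>N^2$. Let $g$ be the $\wedge$ of $M$ blocks, each an $\vee$ of $M$ new variables. Then $H(g)$ is connected and $M$-regular.

Each edge $yy'$ of $H(g)$, with $g(y)=0$ and $g(y')=1$, gives a copy of $F$: replace the value 0 of coordinate $j$ by $y$, and the value 1 by $y'$. Let $F[j]$ be the union of these copies. It is connected and lies in two consecutive levels.

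This operation preserves (R). To see this, put the new coordinates in place of $j$, block by block. The prefix sums of old directions after $j$ increase by $M-1$. A new direction in block $a$ has the former prefix sum of $j$, plus $a-1$.

It also preserves the description by spanning trees, and hence (B): replace edge $j$ by a path of $M$ bundles, each consisting of $M$ parallel edges.

**Claim.** *In any embedding of the abstract graph $F[j]$ in a cube, one of these copies of $F$ has all its former $j$-edges in a single direction.*

We use a distance argument in the spirit of [5]. Let $F$ have $k$ edges of direction $j$. For $y\in V(g)$, let $p_1^y,\dots,p_k^y$ be the images of their endpoints whose new coordinates equal $y$. Choose $y$ to maximise
$$\sum_{a<b}\operatorname{dist}(p_a^y,p_b^y).$$
Let $S$ be the set of coordinates on which the points $p_a^y$ are not all equal. These points lie in a connected copy of $F$, so $|S|<N$.

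For each $a$, the edges $p_a^yp_a^{y'}$ have distinct directions as $y'$ ranges over the $M$ neighbours of $y$. Since $k|S|<M$, there is a neighbour $y'$ for which none of the $k$ directions lies in $S$. On passing from $y$ to $y'$, the distance between the $a$-th and $b$-th points is unchanged if their two directions agree, and increases by 2 otherwise. By maximality, all $k$ directions agree. This proves the claim.

**The graph.** Put $F_j=F_{j-1}[j]$ for $j=1,\dots,5$. Then $F_5$ satisfies (R) and (B). Suppose that it embeds in some $H(f)$.

Apply the claim for $j=5,4,\dots,1$ in turn. This gives an embedding of $F_0$ in $H(f)$ in which edges that shared a direction still share one. By (1), the image lies in two consecutive levels. Two consecutive levels of $Q_4$ contain at most 10 vertices, so the five directions remain distinct. Since $F_0$ is connected, the embedding either preserves the upward orientation of every edge or reverses that of every edge. Thus the five varying coordinates of the image satisfy (4).

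Choose a lowest gate of $f$ with at least two of these five variables below it. Each of its two inputs has exactly one of them below it. On the image, (1) shows that each input equals its varying variable plus a constant. That constant is zero, because the variable takes both values 0 and 1. By (4), the gate therefore receives both $00$ and $11$. This contradicts tightness. ∎

## 6. Spanning-tree patterns of vertices

For $X\subseteq\{0,1\}^d$, a *copy* of $X$ in $Q_n$ is its image under an isomorphism from $Q_d$ to a face of $Q_n$. Let $\operatorname{ex}_{\rm v}(Q_n,X)$ be the largest size of a vertex set containing no copy of $X$.

For a connected multigraph $G$, let $X(G)\subseteq\{0,1\}^{E(G)}$ be its set of spanning trees. Zhu [13] proved that if $G$ has no $K_4$ minor, then $\operatorname{ex}_{\rm v}(Q_n,X(G))=O(n^{-\varepsilon}2^n)$ for some $\varepsilon>0$. This condition is also necessary.

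**Theorem 9.** *If a connected multigraph $G$ has a $K_4$ minor, then for all $n\ge2$,*
$$\operatorname{ex}_{\rm v}(Q_n,X(G))\ge\frac{2^n}{6\lceil\log_2n\rceil}.$$

*Proof.* We can obtain $K_4$ from $G$ by contracting a forest and deleting edges. So $X(G)$ contains a copy of $X(K_4)$, and we may assume that $G=K_4$.

Name the coordinates of $Q_n$ by distinct binary words of length $L=\lceil\log_2n\rceil$. Let $p(i,j)$ be the length of the longest common prefix of $i$ and $j$. Colour each vertex $x$ by
$$|x|\bmod3\qquad\text{and}\qquad\psi(x)=\sum_{i<j}p(i,j)x_ix_j\bmod2L.$$
There are $6L$ colours, so it suffices to show that no copy of $X(K_4)$ is monochromatic.

Let $a,b,c,d$ be the edges of a 4-cycle of $K_4$, in cyclic order. One diagonal forms a spanning tree with any choice of one edge from $\{a,b\}$ and one from $\{c,d\}$. The other diagonal does the same with $\{b,c\}$ and $\{d,a\}$.

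Suppose there is a monochromatic copy, and use $a,b,c,d$ also for the corresponding coordinates of $Q_n$. The embedding complements either all or none of these four coordinates. Otherwise one of the exchanges $a\leftrightarrow b$, $b\leftrightarrow c$, $c\leftrightarrow d$ would change the level by $\pm2$.

Take the alternating sum of $\psi$ over each of the two families of four trees. This gives
$$p(a,b)+p(c,d)\equiv p(a,c)+p(b,d)\equiv p(a,d)+p(b,c)\pmod{2L}.$$
All three sums lie in $[0,2L-2]$, so they are equal as integers.

By symmetry, assume that $p(a,b)$ is the largest of the six prefix lengths. The words are binary, so a third word sharing the common prefix of $a$ and $b$ would share a longer prefix with one of them. Hence $p(a,c)$ and $p(a,d)$ are both less than $p(a,b)$, and $p(b,d)=p(a,d)$. Also $p(c,d)\ge\min\{p(a,c),p(a,d)\}$. Therefore
$$p(a,b)+p(c,d)>p(a,c)+p(a,d)=p(a,c)+p(b,d),$$
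a contradiction. ∎

## 7. The remaining question

By Corollary 2, Zhu's class is exactly the class of zero-density graphs if and only if zero density always implies a power saving. That implication is true for Turán problems in complete graphs and complete uniform hypergraphs. It remains open in the hypercube, where the graph of Proposition 8 is a concrete test case.
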